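\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{\indent\sc Theorem}[section]
\newtheorem{conj}[thm]{\indent\sc Conjecture}
\newtheorem{lem}[thm]{\indent\sc Lemma}
\newtheorem{prop}[thm]{\indent\sc Proposition}
\newtheorem{cor}[thm]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{\indent\sc Definition}
\newtheorem{rem}[thm]{\indent\sc Remark}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tD}{\widetilde{\Delta}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Global generation at critical values]{Global generation of direct images of pluri-adjoint line bundles at critical values}
\author{Claude}
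\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Fujita-type conjecture of Popa and Schnell at an arbitrary point of an $n$-dimensional base. The singularities of the morphism near the point are measured by an integrability exponent $\delta\in(0,1]$. We prove the conjectured bound $a(n+1)$ for every $a$ when $\delta=1$, which covers isolated critical values and locally stable families. For arbitrary $\delta$ we prove it when $a\geq 1+22n\,\delta^{-(n-1)/n}$, and for every $a\geq2$ we prove it up to an additive term of order $(a\delta)^{1-n}$. Examples show that both exponents are optimal.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the following relative form of Fujita's freeness conjecture, and especially its behavior at critical values. We work over $\mathbb{C}$.

\begin{conj}[\cite{PS14} Conjecture 1.3]\label{conj}
Let $Y$ be a smooth projective $n$-fold with an ample line bundle $L$, and let $f\colon X\to Y$ be a surjective morphism from a smooth projective variety. Then $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ is globally generated whenever $a\geq1$ and $b\geq a(n+1)$.
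\end{conj}

Popa and Schnell settled the case of a globally generated $L$, also for log canonical pairs \cite[Theorem 1.7]{PS14}. For arbitrary $L$, bounds at a general point are due to Dutta \cite{Dut}, Deng \cite{Deng} and Dutta--Murayama \cite{DM}. Iwai obtained a bound at every regular value.

\begin{thm}[\cite{Iwai} Theorem 1.4]\label{iwai}
In the setting of Conjecture \ref{conj}, the sheaf $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ is generated at each regular value of $f$ if $b\geq \frac{n(n-1)}{2}+a(n+1)$.
\end{thm}

At critical values, Kawamata \cite{Kaw} studied the case of $a=1$ and a normal crossing discriminant. Ejiri gave a bound valid at all points, but it involves an invariant of $L$ which is not bounded in terms of $n$.

\begin{thm}[\cite{Eji} Theorem 1.3]
In the setting of Conjecture \ref{conj}, suppose that $L^{\otimes j}$ is globally generated. Then $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ is globally generated if $b\geq a(jn+1)$.
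\end{thm}

The case $X=Y$, $a=1$ is Fujita's conjecture itself. After the quadratic bound of Angehrn--Siu \cite{AS} and the linear bound of Han \cite{Han}, it was proved in a recent preprint of OpenAI \cite{OAI}.

Our bounds hold at arbitrary points and do not depend on $L$. Let $\rho$ be the density of the push-forward by $f$ of a volume form of $X$. We write $\delta(y)$ for the supremum of the numbers $\delta<1$ such that $\rho^{1/(1-\delta)}$ is locally integrable on a punctured neighborhood of $y$. The same definition applies to Kawamata log terminal (klt) pairs (Definition \ref{def}), and we always have $0<\delta(y)\leq1$.

\begin{thm}\label{main}
Let $(X,\Delta)$ be a projective klt $\QQ$-pair, $f\colon X\to Y$ a surjective morphism onto a smooth projective $n$-fold, and $L$ an ample line bundle on $Y$. Let $y\in Y$ be any point and put $\delta=\delta(y)$. If $a\geq1$ and $a(K_X+\Delta)$ is Cartier, then
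$$f_*\OO_X\bigl(a(K_X+\Delta)\bigr)\otimes L^{\otimes b}$$
is generated by its global sections at $y$
\begin{enumerate}
\item for all $b\geq a(n+1)$, when $\delta=1$;
\item for all $b\geq a(n+1)$, when $a\geq 1+\min\{n\delta^{-1},\ 22n\,\delta^{-(n-1)/n}\}$;
\item for all $b\geq a(n+1)+22^n\kappa^{1-n}$, where $\kappa=\min\{1,(a-1)\delta\}$, when $a\geq2$.
\end{enumerate}
\end{thm}

Combined with the estimates for $\delta(y)$ in Lemma \ref{delta}, this gives the following.

\begin{cor}
The conclusion of Conjecture \ref{conj} holds at $y$ in each of the following cases.
\begin{enumerate}
\item The point $y$ is a regular value or an isolated critical value.
\item The morphism $f$ is flat with semi-log canonical fibers over a punctured Zariski neighborhood of $y$.
\item The section $\wedge^n df$ vanishes to order at most $q$ at each point of $f^{-1}(y)$, and $a\geq 1+n(q+1)$.
\end{enumerate}
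\end{cor}

In the first two cases nothing is assumed about the fiber over $y$. Our second result shows that the exponents of $\delta$ in Theorem \ref{main} cannot be improved in any dimension $n\geq2$.

\begin{thm}\label{sharp}
Let $n\geq2$, $a\geq1$ and $r$ be integers with $16(n+1)a\leq r^{(n-1)/n}$. Then there are $f\colon X\to Y$ and $L$ as in Conjecture \ref{conj}, and a point $y$ with $\delta(y)\geq 1/r$, such that $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ is not generated at $y$ for any
$$b\leq\frac14\Bigl(\frac{r}{16(n+1)a}\Bigr)^{n-1}.$$
This range contains $b=a(n+1)$.
\end{thm}

Thus, among morphisms with $\delta(y)\geq\delta$, the conjectured bound begins to hold at $a\approx\delta^{-(n-1)/n}$. Well below this threshold, the optimal bound for $a\geq2$ is $b\approx(a\delta)^{1-n}$. Both statements are up to factors depending only on $n$.

\begin{rem}
For $a=1$ and $\delta<1$ we obtain a bound only when $n=2$, namely $b>4/\delta$ (Proposition \ref{surf}). We do not know whether a bound in terms of $n$ and $\delta$ exists for $a=1$ and $n\geq3$.
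\end{rem}

Section 2 contains the definition of $\delta(y)$ and the results that we quote. Section 3 contains the key inequality, which says that $K_X+\Delta$ dominates $\delta f^*K_Y$ up to a controlled multiple of $f^*L$. This is useful because the Seshadri constants of adjoint bundles have effective lower bounds, while those of $L$ do not. Theorem \ref{main} is proved in Section 4 and Theorem \ref{sharp} in Section 5. Section 6 derives from the method of \cite{OAI} the form of Fujita's conjecture that we need.

\section{Preliminary}
We keep the notation of Theorem \ref{main}, write line bundles additively when convenient, and put $\FF_a=f_*\OO_X(a(K_X+\Delta))$. For a $\QQ$-divisor $D=\sum c_i\operatorname{div}(g_i)$ we write $\varphi_D=\sum c_i\log|g_i|^2$.

\begin{dfn}\label{def}
Take $m$ with $m(K_X+\Delta)$ Cartier and a smooth metric $h$ on this line bundle. For a local generator $\sigma$, viewed as a meromorphic pluricanonical form, put $dV_{X,\Delta}=|\sigma|^{2/m}/|\sigma|_h^{2/m}$. This measure is finite because $(X,\Delta)$ is klt. Write $f_*dV_{X,\Delta}=\rho\,dV_Y$ with $dV_Y$ a smooth volume form. We define $\delta(y)$ as the supremum of all $\delta\in[0,1)$ such that $\rho^{1/(1-\delta)}\in L^1_{\rm loc}(V\setminus\{y\})$ for some Euclidean neighborhood $V$ of $y$.
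\end{dfn}

Such exponents were studied by Glazer, Hendel and Sodin \cite{GHS}, to whom the estimate by the Jacobian in (1) below is due.

\begin{lem}\label{delta}
\begin{enumerate}
\item We have $\delta(y)>0$. If $X$ is smooth, $\Delta=0$, and $\wedge^ndf$ vanishes to order at most $q$ everywhere over a punctured neighborhood of $y$, then $\delta(y)\geq1/(q+1)$.
\item If $f\colon(X,\Delta)\to Y$ is locally stable, that is, flat with semi-log canonical fibers, over a punctured Zariski neighborhood of $y$, then $\delta(y)=1$.
\item Let $0<\delta<\delta(y)$, and let $G$ be an effective $\QQ$-divisor such that $(Y,G/\delta)$ is klt on a punctured neighborhood of $y$. Then $(X,\Delta+f^*G)$ is klt over a punctured neighborhood of $y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We work on $X$ in the smooth case and on a log resolution in general. Locally, complete $f$ by algebraic coordinates to a generically finite map $\Phi=(f,x_{n+1},\dots,x_{\dim X})$ with Jacobian $J$. Let $\psi\geq0$ be supported in the chart, and let $d\lambda$ be the Lebesgue measure. The density of $\Phi_*(\psi\,d\lambda)$ is a sum of boundedly many terms $\psi|J|^{-2}$. Hence the integral of its $(1+c)$-th power is at most a constant times $\int\psi^{1+c}|J|^{-2c}d\lambda$.

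Since the pair is klt, we may take $\psi\in L^{1+\varepsilon}$, and the integral is finite for small $c>0$. In the smooth case $\psi$ is bounded and we can arrange that $J$ has order at most $q$, so the integral is finite for $c<1/q$. Integrating out the last variables preserves $L^{1+c}$.

(2) Over the punctured neighborhood, the $k$-fold fiber product of $(X,\Delta)$ is locally stable with klt general fiber. Its log canonical centers dominate the base \cite[Theorem 4.54, Corollary 4.56]{Kol23}, so it is klt. Its measure pushes forward to a density comparable to $\rho^k$. Hence $\rho^k$ is locally integrable for all $k$.

(3) By H\"older's inequality, $e^{-\varphi_G}\rho$ is locally integrable on a punctured neighborhood of $y$.
\end{proof}

We shall use the following four known theorems.

\begin{thm}[\cite{BP08}, \cite{BP10} Section A.2, \cite{PT}]\label{BP}
Let $p\colon M\to Y$ be a surjective morphism of smooth projective varieties, and let $(M,\Theta)$ be a klt pair with simple normal crossing (snc) boundary. Assume that $m\Theta$ is integral and $p_*\OO_M(m(K_M+\Theta))\neq0$. Then $m(K_{M/Y}+\Theta)$ carries a singular metric $h_m$ with semipositive curvature current such that, for general $z\in Y$ and every section $u$ on the fiber $M_z$,
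$$\sup_{M_z}|u|_{h_m}^{2/m}\leq\int_{M_z}|u|^{2/m}e^{-\varphi_\Theta}.$$
\end{thm}

The case of disconnected fibers follows from the connected one by resolving the Stein factorization and adding the ramification divisor.

\begin{thm}[Ohsawa--Takegoshi--Manivel, \cite{Dem} Chapter 13]\label{OT}
Let $M$ be a manifold which is projective over a Stein manifold or a point. Let $A$ be a line bundle with a smooth semipositive metric, and $\mathcal{L}$ a line bundle with a singular metric of semipositive curvature. Let $s=(s_1,\dots,s_n)$ be sections of $A$ with $|s|\leq1$ which vanish transversally along $S=\{s=0\}$. Then a section $u$ of $K_M+\mathcal{L}+(n+1)A$ on $S$ extends to a section $U$ on $M$ with
$$\int_M|U|^2\leq C_n\int_S\frac{|u|^2}{|\wedge^nds|^2},$$
provided that the right hand side is finite.
\end{thm}

\begin{thm}[\cite{Kol95} Theorem 10.19]\label{van}
Let $p\colon M\to Y$ be a surjective morphism of smooth projective varieties. If a line bundle $\mathcal{N}$ satisfies $\mathcal{N}\sim_\QQ K_M+\Theta+p^*A$ with $(M,\Theta)$ klt and $A$ an ample $\QQ$-divisor, then $H^i(Y,p_*\mathcal{N})=0$ for $i>0$.
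\end{thm}

\begin{thm}[\cite{Dem96}]\label{jets}
For $s\geq1$ and $m_s=2+\binom{3n+2s-1}{n}$, the bundle $2K_Y+m_sL$ generates $s$-jets at every point. In particular $(2K_Y+m_sL)\cdot\Gamma\geq s\mult_y\Gamma$ for every irreducible curve $\Gamma$ through $y$.
\end{thm}

We also need the following strong form of Fujita's conjecture. It is proved in Section 6 by the method of \cite{OAI}.

\begin{thm}\label{isol}
For each $y\in Y$ there are a rational number $t<n+1$ and an effective $\QQ$-divisor $G\sim_\QQ tL$ such that $y$ is an isolated point of the non-klt locus of $(Y,G)$.
\end{thm}

\section{Positivity on the relative canonical model}
In this section we assume that $(Y,L)\not\cong(\PP^n,\OO(1))$. Then $K_Y+nL$ is nef by \cite[Theorem 1]{Fuj87}. We also assume that $\FF_m\neq0$ for some $m$.

\subsection{The nef threshold}
The first lemma adapts a vanishing argument of Fujita \cite{Fuj87}.

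\begin{lem}\label{ray}
Let $(Z,\Theta)$ be a projective klt pair and $g\colon Z\to Y$ a morphism such that $K_Z+\Theta$ is $g$-ample. Then $K_Z+\Theta+ng^*L$ is nef.
\end{lem}

\begin{proof}
Otherwise the cone theorem gives an extremal ray on which both $K_Z+\Theta$ and $K_Z+\Theta+ng^*L$ are negative. Let $h\colon Z\to Z_1$ be its contraction. No curve of the ray is contracted by $g$, so $g$ is finite on the fibers of $h$. Let $T$ be a component of a fiber of the largest dimension $r$. Then $1\leq r\leq n$.

For $1\leq j\leq n$ the divisor $-jg^*L-(K_Z+\Theta)$ is $h$-ample. Hence $R^rh_*\OO_Z(-jg^*L)=0$ by Kawamata--Viehweg vanishing. As $R^{r+1}h_*$ vanishes on coherent sheaves, we get $H^r(T,-jg^*L)=0$. Let $T'\to T$ be a resolution and $L'$ the pull-back of $L$. The direct image of $\omega_{T'}$ embeds in the dualizing sheaf of $T$, so duality gives $H^0(T',K_{T'}+jL')=0$.

Since $L'$ is nef and big, the polynomial $\chi(K_{T'}+jL')$, of degree $r$, vanishes at $j=1,\dots,n$. Therefore $r=n$, and $T'\to Y$ is surjective and generically finite. It follows that $H^0(Y,K_Y+jL)=0$ for $1\leq j\leq n$, so
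$$\chi(K_Y+jL)=\frac{L^n}{n!}(j-1)\cdots(j-n).$$
Comparing the coefficients of $j^{n-1}$ gives $K_Y\cdot L^{n-1}=-(n+1)L^n$. This contradicts the nefness of $K_Y+nL$.
\end{proof}

By the canonical bundle formula \cite[Theorem 4.5]{FM}, there are a smooth projective variety $q\colon S\to Y$, a klt boundary $B_S$ and a nef $\QQ$-divisor $M_S$ with the following properties. The divisor $D_S=K_S+B_S+M_S$ is big over $Y$, and its section algebra over $Y$ agrees with $\bigoplus\FF_m$ in sufficiently divisible degrees.

Choose $\lambda$ such that $D_S+\lambda q^*L$ is big. For small rational $\varepsilon>0$, Kodaira's lemma shows that $B_S+M_S+\varepsilon(D_S+\lambda q^*L)$ is $\QQ$-linearly equivalent to a klt boundary. By \cite[Theorem 1.2]{BCHM}, the resulting pair has a log canonical model over $Y$. We obtain a normal projective variety $g\colon Z\to Y$ and a $g$-ample $\QQ$-Cartier divisor $P$, both independent of $\varepsilon$, such that $\FF_m=g_*\OO_Z(mP)$ for sufficiently divisible $m$. Moreover, there are klt boundaries $\Theta_\varepsilon$ on $Z$ with
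$$K_Z+\Theta_\varepsilon\sim_\QQ(1+\varepsilon)P+\varepsilon\lambda g^*L.$$
Applying Lemma \ref{ray} and letting $\varepsilon\to0$, we obtain the following.

\begin{prop}\label{nef}
The divisor $P+ng^*L$ is nef. Hence, for rational $t>n$, the divisor $P+tg^*L$ is ample, and $\FF_m\otimes L^{\otimes mt}$ is globally generated for sufficiently divisible $m$.
\end{prop}

\subsection{Comparison with the canonical bundle of the base}\label{model}
Take a log resolution $\mu\colon\tX\to X$ with a morphism $\pi\colon\tX\to Z$, and put $p=f\circ\mu=g\circ\pi$. Write
$$K_{\tX}+\tD=\mu^*(K_X+\Delta)\sim_\QQ\pi^*P+N,$$
where $mN\geq0$ is the fixed part of $m\mu^*(K_X+\Delta)$ over $Y$ for sufficiently divisible $m$. We blow up $\tX$ further whenever a divisor on it is needed to have snc support.

Let $\tD=\tD^+-\tD^-$ be the decomposition into positive and negative parts, and put $E_0=N+\tD^-$. Since $\tD^-$ is $\mu$-exceptional, we have
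\begin{equation}\label{fix}
K_{\tX}+\tD^+\sim_\QQ\pi^*P+E_0,\qquad p_*\OO_{\tX}\bigl(m(\pi^*P+E_0)\bigr)=g_*\OO_Z(mP)
\end{equation}
for sufficiently divisible $m$.

The next lemma combines the Bergman metric with the extension theorem as in \cite{BP08,Deng}, but keeps track of the constant.

\begin{lem}\label{bergman}
There is a line bundle $H$ on $Y$ with the following property. Let $m$ be sufficiently divisible, and let $\{U_i\}$ be a basis of the sections of $\mathcal{M}_m=m(P-g^*K_Y)+g^*H$. Then, for a smooth metric on $\pi^*\mathcal{M}_m$ and some constant $C$,
$$\sum_i|U_i|^2\geq C^{-1}(\rho\circ p)^{-m}\quad\text{almost everywhere on }\tX.$$
\end{lem}

\begin{proof}
Fix a very ample $A$ on $Y$ and put $H=K_Y+(n+1)A$. Equip $\mathcal{L}=(m-1)K_{\tX/Y}+m\tD^+$ with the semipositive metric $h=h_m^{1-1/m}e^{-\varphi_{\tD^+}}$, where $h_m$ is given by Theorem \ref{BP}. Then
$$K_{\tX}+\mathcal{L}+(n+1)p^*A=\pi^*\mathcal{M}_m+mE_0,$$
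and by \eqref{fix} the sections of this bundle are those of $\mathcal{M}_m$. The constants $C$ below may depend on $m$ but not on the points chosen.

Let $x\in\tX$ lie over a general point $z$. As $\mathcal{M}_m$ is $g$-free and $Z$ is compact, there is a section $\sigma$ of $\mathcal{M}_m$ over a neighborhood of $z$ with $|\sigma|\leq1$ on $\tX_z$ and $|\sigma(x)|\geq C^{-1}$. Let $u$ be the corresponding section of $\pi^*\mathcal{M}_m+mE_0$ on $\tX_z$. Since $\tD^+-E_0\leq\tD$, we have
$$\int_{\tX_z}|u|^{2/m}e^{-\varphi_{\tD^+}}\leq C\rho(z).$$
Theorem \ref{BP} then gives $\int_{\tX_z}|u|_h^2\leq C\rho(z)^m$.

Choose sections $s_1,\dots,s_n$ of $A$ vanishing at $z$, with $|s|\leq1$ and $|\wedge^nds|(z)\geq C^{-1}$. We take them general, so that their common zeros are transversal and are regular values of $p$. Extend $u$ by zero to the fibers over the other common zeros. Theorem \ref{OT} gives a global section $U$ extending $u$ with $\int_{\tX}|U|_h^2\leq C\rho(z)^m$.

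The metric $h$ is bounded below by a smooth metric, and the space of sections is finite dimensional. Hence $U=\sum c_iU_i$ with $\sum|c_i|^2\leq C\rho(z)^m$. As a section of $\mathcal{M}_m$, $U$ takes the value $\sigma(x)$ at $x$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{prop}\label{key}
Let $\gamma\subset Z$ be an irreducible curve whose image is a curve through $y$. Then
$$(P+ng^*L)\cdot\gamma\ \geq\ \delta(y)\;g^*(K_Y+nL)\cdot\gamma .$$
\end{prop}

\begin{proof}
Take a rational $c>0$ with $c/(1+c)<\delta(y)$, so that $\rho^{1+c}$ is locally integrable on some $V\setminus\{y\}$. For compact $K\subset V\setminus\{y\}$, Lemma \ref{bergman} gives
$$\int_{p^{-1}(K)}\Bigl(\sum|U_i|^2\Bigr)^{-c/m}dV_{X,\Delta}\leq C\int_K\rho^{1+c}\,dV_Y<\infty .$$
Let $D$ be $c/m$ times the average of many general members of $|\mathcal{M}_m|$. Then
$$D\sim_\QQ c(P-g^*K_Y)+\tfrac cm g^*H,$$
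and $(\tX,\tD+\pi^*D)$ is sub-klt over $V\setminus\{y\}$.

After blowing up, the divisor $\tD-N+\pi^*D$ has snc support. Write it as $\Theta+E'-E$, where $\Theta$, $E'$ and $-E$ collect the components with coefficients in $(0,1)$, $[1,\infty)$ and $(-\infty,0)$, respectively. Then $E\leq E_0$, the closed set $p(E')$ does not meet $V\setminus\{y\}$, and
$$K_{\tX}+\Theta\sim_\QQ\pi^*(P+D)+E-E'.$$
The divisor $P+D$ is the sum of $(1+c)P$ and a pull-back from $Y$, up to $\QQ$-linear equivalence. So by \eqref{fix}, for sufficiently divisible $l$, there is an inclusion
$$p_*\OO_{\tX}\bigl(l(K_{\tX}+\Theta)\bigr)\subset g_*\OO_Z\bigl(l(P+D)\bigr)$$
which is an equality outside $p(E')$.

Apply Proposition \ref{nef} to the klt pair $(\tX,\Theta)$. For rational $t>n$ and sufficiently divisible $l$, the left hand side twisted by $L^{\otimes lt}$ is globally generated. Since $P+D$ is $g$-ample, $l(P+D+tg^*L)$ has no base point outside $g^{-1}(p(E'))$. The curve $g(\gamma)$ is not contained in $p(E')$, so $(P+D+tg^*L)\cdot\gamma\geq0$. Letting $t\to n$ and $m\to\infty$, we obtain
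$$(1+c)(P+ng^*L)\cdot\gamma\geq c\,g^*(K_Y+nL)\cdot\gamma .$$
Finally let $c/(1+c)\to\delta(y)$.
\end{proof}

\section{Proof of Theorem \ref{main}}
The proof runs as follows. A singularity imposed at $y$ defines a subsheaf $\mathcal{G}\subset\FF_a$. The $L^2$ extension theorem shows that $\mathcal{G}$ lies in $\mathfrak{m}_y\FF_a$, and a vanishing theorem lifts the sections of the quotient. For (1) the singularity is given by Theorem \ref{isol}. For (2) and (3) it is $\mathfrak{m}_y^n$, and the necessary positivity comes from Proposition \ref{key}.

\subsection{Set up}
We may assume that $\FF_a\neq0$. By \cite[Theorem 1.7]{PS14} we may also assume that $(Y,L)\not\cong(\PP^n,\OO(1))$. We use the notation of Section \ref{model}.

Let $\mathfrak{a}\subset\OO_Y$ be a nonzero ideal and $c>0$ a rational number. We may assume that $\mathfrak{a}\OO_{\tX}=\OO_{\tX}(-F)$. Put $\Xi=\tD+(a-1)N$ and
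\begin{align*}
\mathcal{N}_c&=a\mu^*(K_X+\Delta)-\lfloor\Xi+cF\rfloor\\
&\sim_\QQ K_{\tX}+\{\Xi+cF\}+(a-1)\pi^*P-cF .
\end{align*}
Let $\mathcal{G}=p_*\OO_{\tX}(\mathcal{N}_c)$, and define $\mathcal{N}_0$ by the same formula with $c=0$.

The negative part of $\lfloor\Xi+cF\rfloor$ is $\mu$-exceptional, so $\mathcal{G}\subset\FF_a$. Every local section of $\FF_a$ vanishes along $\lceil aN\rceil$. Over an open set where all coefficients of $\tD+cF$ are less than $1$, we have $\lfloor\Xi+cF\rfloor\leq\lceil aN\rceil$, and hence $\mathcal{G}=\FF_a$ there. In particular $p_*\OO_{\tX}(\mathcal{N}_0)=\FF_a$.

\subsection{Local division}
The following lemma is a version of the subadditivity theorem of Demailly, Ein and Lazarsfeld \cite{DEL}, and we use their diagonal argument.

\begin{lem}\label{div}
If $(Y,\mathfrak{a}^c)$ is not klt at $y$, then $\mathcal{G}_y\subset\mathfrak{m}_y\FF_{a,y}$.
\end{lem}

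\begin{proof}
Let $s$ be a section of $\mathcal{G}$ near the closure of a small coordinate ball $V$ centered at $y=0$. Put $\varphi=c\log\sum|g_i|^2$ for generators $g_i$ of $\mathfrak{a}$. Over $V$, the bundle $\mathcal{N}_0-K_{\tX}\sim_\QQ\{\Xi\}+(a-1)\pi^*P$ has a semipositive metric $h$ whose only singularity is $e^{-\varphi_{\{\Xi\}}}$. As a section of $\mathcal{N}_0$, $s$ vanishes along $\lfloor\{\Xi\}+cF\rfloor$. Therefore
$$\int_{p^{-1}(V)}|s|_h^2\,e^{-\varphi\circ p}<\infty.$$

The graph of $p$ in $p^{-1}(V)\times V$ is cut out by the bounded functions $z_i-p_i(x)$, whose differentials are uniformly independent. Theorem \ref{OT}, with $A$ trivial, gives a holomorphic family $S(x,z)$ of sections of $\mathcal{N}_0$ such that
$$S(x,p(x))=s(x),\qquad \int_{p^{-1}(V)\times V}|S(x,z)|_h^2\,e^{-\varphi(z)}<\infty .$$
Since $e^{-\varphi}$ is not integrable at $0$, we have $S(x,0)=0$ for all $x$. Thus $S=\sum z_iS_i$ with $S_i$ holomorphic, and $s=\sum p_i(x)\,S_i(x,p(x))$. Each $S_i(x,p(x))$ is a holomorphic section of $\FF_a$ on $V$. The lemma follows, because the analytic local ring is faithfully flat over the algebraic one.
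\end{proof}

\subsection{Global extension}
\begin{prop}\label{crit}
The sheaf $\FF_a\otimes L^{\otimes b}$ is generated at $y$ if the following conditions hold.
\begin{enumerate}
\item[(i)] $(Y,\mathfrak{a}^c)$ is not klt at $y$.
\item[(ii)] The coefficients of $\tD+cF$ are less than $1$ over a punctured neighborhood of $y$.
\item[(iii)] $(a-1)\pi^*P+\tau p^*L-cF$ is semiample for some rational $\tau<b$.
\end{enumerate}
\end{prop}

\begin{proof}
By (iii), $\mathcal{N}_c+bp^*L\sim_\QQ K_{\tX}+\Theta+(b-\tau)p^*L$ for a klt boundary $\Theta$. Theorem \ref{van} gives $H^1(Y,\mathcal{G}\otimes L^{\otimes b})=0$. By (ii), the support of $\FF_a/\mathcal{G}$ contains no point near $y$ other than $y$. Hence $H^0(Y,\FF_a\otimes L^{\otimes b})$ surjects onto the stalk $(\FF_a/\mathcal{G})_y$. By (i) and Lemma \ref{div}, this stalk surjects onto $\FF_a/\mathfrak{m}_y\FF_a$. We conclude by Nakayama's lemma.
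\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Take $G\sim_\QQ tL$ as in Theorem \ref{isol}, and choose $\mathfrak{a}$ and $c$ with $cF=p^*G$. Then (i) holds. For $\delta'<1$ close to $1$, the pair $(Y,G/\delta')$ is still klt on a punctured neighborhood of $y$. So (ii) follows from Lemma \ref{delta} (3). By Proposition \ref{nef}, (iii) holds with $\tau=(a-1)(n+\varepsilon)+t$ for small $\varepsilon>0$, as soon as $b\geq an+1$. Since $a(n+1)\geq an+1$, this proves (1).
\end{proof}

\begin{lem}\label{sesh}
Let $a\geq2$ and $0<\kappa\leq(a-1)\delta(y)$. Suppose that $t>0$ satisfies
\begin{equation}\label{ineq}
\bigl(\kappa(K_Y+nL)+tL\bigr)\cdot\Gamma\geq n\mult_y\Gamma
\end{equation}
for every irreducible curve $\Gamma$ through $y$. Then $\FF_a\otimes L^{\otimes b}$ is generated at $y$ for all $b>(a-1)n+t$.
\end{lem}

\begin{proof}
Take $\mathfrak{a}=\mathfrak{m}_y$ and $c=n$. Conditions (i) and (ii) are clear. Let $Y'\to Y$ be the blow-up of $y$, with exceptional divisor $E$, and let $Z'\subset Z\times Y'$ be the closure of the graph of $g$. The morphism $\pi$ factors through $Z'$. Omitting pull-backs, consider on $Z'$ the divisors
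$$D_\tau=(a-1)P+\tau L-nE .$$
For large $\tau$ this is the restriction of an ample divisor on $Z\times Y'$. We claim that $D_{\tau_0}$ is nef for $\tau_0=(a-1)n+t$. Then $D_\tau$ is ample for all $\tau>\tau_0$, which gives (iii).

Let $\gamma\subset Z'$ be an irreducible curve. If $\gamma$ is contracted in $Y$, then $D_\tau\cdot\gamma$ is independent of $\tau$, and hence positive. Otherwise $\gamma$ maps with some degree $k$ onto a curve $\Gamma\subset Y$, and $E\cdot\gamma=k\mult_y\Gamma$. If $y\notin\Gamma$, the claim follows from Proposition \ref{nef}. If $y\in\Gamma$, Proposition \ref{key} and the nefness of $K_Y+nL$ give
$$D_{\tau_0}\cdot\gamma\geq k\Bigl(\bigl(\kappa(K_Y+nL)+tL\bigr)\cdot\Gamma-n\mult_y\Gamma\Bigr)\geq0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2) and (3)]
The bundle $K_Y+(n+1)L$ is ample, and it is free by (1) applied to the identity of $Y$. So its Seshadri constants are at least $1$ \cite[Example 5.1.18]{Laz}, and \eqref{ineq} holds with $\kappa=t=n$. This proves (2) when $(a-1)\delta\geq n$.

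Next let $0<\kappa\leq1$ and $s=\lceil2n/\kappa\rceil$. Multiply the inequality of Theorem \ref{jets} by $n/s\leq\kappa/2$. Since $K_Y+nL$ is nef and $3n+2s-1\leq8n/\kappa$, we see that \eqref{ineq} holds with
\begin{equation}\label{tk}
t=\frac\kappa2\binom{3n+2s-1}{n}\leq\frac\kappa2\Bigl(\frac{8\exp(1)}{\kappa}\Bigr)^n<22^n\kappa^{1-n}.
\end{equation}
Taking $\kappa=\min\{1,(a-1)\delta\}$ proves (3).

Finally suppose that $a-1\geq22n\,\delta^{-(n-1)/n}$, and put $\kappa=22\delta^{1/n}$. Then $(a-1)\delta\geq n\kappa$. If $\kappa\geq1$, we are in the case already treated. If $\kappa<1$, then \eqref{tk} gives $t<22\delta^{-(n-1)/n}\leq a-1$, so $a(n+1)>(a-1)n+t$. This completes the proof of (2).
\end{proof}

On surfaces the case $a=1$ can be treated directly.

\begin{prop}\label{surf}
If $n=2$ and $a=1$, then $\FF_1\otimes L^{\otimes b}$ is generated at $y$ for all $b>4/\delta(y)$.
\end{prop}

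\begin{proof}
Take a rational $t$ with $4/\delta(y)<t<b$. On the blow-up of $y$, the divisor $tL-2E$ is big. Let $P_0+N_0$ be its Zariski decomposition, and put $\beta=N_0\cdot L\in[0,tL^2]$. The Hodge index theorem gives
$$(t^2L^2-4)L^2\leq P_0^2\,L^2\leq(tL^2-\beta)^2\leq tL^2(tL^2-\beta),$$
so $\beta\leq4/t<\delta(y)$. The nef and big divisor $P_0$ is $\QQ$-linearly equivalent to effective divisors with arbitrarily small coefficients. Hence there is an effective $G\sim_\QQ tL$ with $\mult_yG\geq2$ and all coefficients less than $\delta(y)$. Its support is smooth on a punctured neighborhood of $y$. Now apply Lemma \ref{delta} (3) and Proposition \ref{crit} with $cF=p^*G$.
\end{proof}

\section{On the optimality}
Here we prove Theorem \ref{sharp}. As in Miranda's examples of small Seshadri constants \cite[Section 5.2]{Laz}, the base contains a curve of degree one with many branches through $y$. We construct $X$ so that the normalization of this curve embeds in $X$ with small canonical degree.

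Put $\alpha=8(n+1)a$ and
$$d=\lfloor r/\alpha\rfloor,\quad e=d^{n-1},\quad m=(d-1)d^{n-2},\quad j=\lceil de/r\rceil,\quad k=jr .$$
The hypothesis gives $d\geq2$ and $e\geq(r/2\alpha)^{n-1}\geq2\alpha$. In particular, the range of $b$ in the theorem contains $a(n+1)$ and is contained in $b\leq e/4$. Moreover $m\geq e/2$, and $j\leq e/\alpha+1$ gives $a(n+1)j<e/4$. Hence
\begin{equation}\label{num}
a\bigl((n+1)j-2\bigr)+b<m-1\qquad\text{for } b\leq e/4 .
\end{equation}

\subsection{The base}
Put $C_1=\PP^1$. Given $C_i\subset\PP^i$, let $C_{i+1}\subset\PP^{i+1}$ be the intersection of the cone over $C_i$ with the hypersurface $x_{i+1}A_i=B_i$. Here $A_i$ and $B_i$ are general forms in $x_0,\dots,x_i$ of degrees $d-1$ and $d$. Away from the vertex, $C_{i+1}$ is the graph of $B_i/A_i$ over $C_i$.

Thus $C_n$ is an integral rational curve of degree $e$, and it is a complete intersection of hypersurfaces of degree $d$. Let $\nu=[\nu_0:\dots:\nu_n]\colon\PP^1\to C_n$ be the normalization, and let $y$ be the last vertex. Then $\nu^{-1}(y)$ consists of the $m$ zeros of $A_{n-1}$.

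Let $B\subset C_n$ be the set of $(d+1)e$ smooth points cut out by a general hypersurface of degree $d+1$. Let $Y\to\PP^n$ be the blow-up of $B$, with exceptional divisors $E_i$, and let $C\subset Y$ be the strict transform of $C_n$. The divisor $D=\OO(d+1)-\sum E_i$ is free and $D\cdot C=0$.

The morphism given by $D$ contracts no other curve. Indeed, $D$ is ample on each $E_i$. On any other curve some equation $Q$ of $C_n$ of degree $d$ is nonzero, and then the sections $x_0Q,\dots,x_nQ$ define a nonconstant map. Since $E_1\cdot C=1$, the divisor $L=E_1+\lambda D$ is ample for large $\lambda$, and $L\cdot C=1$.

\subsection{The total space}
Let $W_0=\PP(\OO(1,0)\oplus\OO(0,e))$ over $\PP^n\times\PP^1$. We denote by $M$ the tautological bundle, by $\lambda_0,\lambda_1$ the fiber coordinates, and by $u$ the point of $\PP^1$. The sections
$$g_i=\lambda_0x_i-\lambda_1\nu_i(u)\qquad(0\leq i\leq n)$$
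of $M$ vanish transversally along a curve $\Sigma\cong\PP^1$, which maps to $\PP^n$ by $\nu$.

Since $k\geq de$, there is a binary form $\phi$ of degree $e+k$ with simple zeros which vanishes on $\nu^{-1}(B)$ and nowhere on $\nu^{-1}(y)$. Let $W\to W_0$ be the blow-up of the points $\Sigma\cap\{\phi=0\}$, with total exceptional divisor $E_W$. Put
$$\mathcal{T}=M+\OO_{\PP^1}(k)-E_W.$$
This bundle is generated by $\lambda_1\phi$ and the products of the $g_i$ with binary forms of degree $k$. It is trivial on the strict transform of $\Sigma$, which we still call $\Sigma$. The $g_i$ become sections of $\mathcal{T}-\OO_{\PP^1}(k)$ which cut out $\Sigma$ transversally.

Over $U=\PP^n\setminus\nu(\{\phi=0\})$, which contains $y$, the map $W\to\PP^n$ is smooth and $\mathcal{T}$ is relatively ample. Since $\nu$ is an immersion at $\nu^{-1}(B)$, the ideal of $B$ pulls back to the ideal of $E_W$ near $\Sigma\cap E_W$ over $B$. So $W\dashrightarrow Y$ is a morphism near $\Sigma$.

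Replace the $g_i$ by general linear combinations. Take general sections $\tau$ of $\mathcal{T}$ and $\tau'$ of $2l\mathcal{T}$, where $l\gg0$. Neither vanishes at any point of $\Sigma$, and the divisor of $g_0\cdots g_n\tau\tau'$ is snc by Bertini's theorem. Let $X_1\to W$ be the finite cover defined by
$$[w_0^r:\dots:w_n^r:w^r]=[g_0:\dots:g_n:\tau],$$
where $w_i/w$ takes values in $\OO_{\PP^1}(-j)$. Locally this cover extracts $r$-th roots of some coordinates, so $X_1$ is smooth. It is totally ramified along $\Sigma$, so $X_1$ is connected. The curve $\{w_0=\dots=w_n=0\}\cong\Sigma$ has normal bundle $\OO(-j)^{\oplus(n+1)}$.

Let $X_2\to X_1$ be the double cover branched along $\tau'=0$. It is smooth, and $K_{X_2}$ is the pull-back of $K_{X_1}+l\mathcal{T}$. The above curve lifts to a curve $\Sigma_2\subset X_2$ along which the cover is \'etale. Let $f\colon X\to Y$ resolve the map $X_2\dashrightarrow Y$ without changing $X_2$ over $U$ or near $\Sigma_2$. Then
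\begin{equation}\label{deg}
K_X\cdot\Sigma_2=(n+1)j-2,\qquad f^*L\cdot\Sigma_2=1 .
\end{equation}

\subsection{Proof of Theorem \ref{sharp}}
Over $U$, the push-forward to $W$ of a volume form of $X$ has density bounded by a constant times
$$|g_0\cdots g_n\tau|^{-2(1-1/r)}\,|\tau'|^{-1}.$$
This is locally in $L^q$ for $q<r/(r-1)$. Integration along the fibers of a proper submersion preserves $L^q$, so $\delta(y)\geq1/r$.

The curve $\Sigma_2$ meets $f^{-1}(y)$ in $m$ points, whose images in $X_1$ are distinct. Since $\mathcal{T}$ is relatively ample on $X_1$ over $U$ and $l\gg0$, the sections of $f_*(K_X^{\otimes a})$ near $y$ take arbitrary values at these points.

Suppose that $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ is generated at $y$. Then the global sections of $aK_X+bf^*L$ also take arbitrary values at these points. So this bundle has degree at least $m-1$ on $\Sigma_2\cong\PP^1$. By \eqref{num} and \eqref{deg}, this is impossible for $b\leq e/4$. \qed

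\section{Isolated non-klt points}
It remains to prove Theorem \ref{isol}. Steps 1--3 below are the minimization argument of \cite{OAI}: the exponential functional, its attainment, and the comparison of a tangential variation with the Brunn--Minkowski inequality all come from there. That paper then lifts a section directly. We need a divisor instead, and Step 4 obtains it from a summation formula for multiplier ideals.

Let $E$ be the exceptional divisor of the blow-up of $y$. If the Seshadri constant $\varepsilon(L;y)$ is at least $1$, then $tL-nE$ is ample for $t>n$, and a general $\QQ$-divisor in this class gives $G$. So assume that $\varepsilon(L;y)<1$; in particular $n\geq2$. By \cite[Theorem 2.3]{KF}, we have $\vol(L-xE)\geq L^n-x^n$, and equality does not hold on all of $[0,1]$. Hence
\begin{equation}\label{S}
\frac1{L^n}\int_0^\infty\vol(L-xE)\,dx>\frac n{n+1}.
\end{equation}

By a valuation we mean a nontrivial quasi-monomial valuation $v$, with log discrepancy $A(v)$. We say that $v$ \emph{passes through} $x$ if its closed center contains $x$. We use two standard facts (see \cite{JM}).
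\begin{enumerate}
\item[(V1)] If $v$ passes through $x$, then $v\leq A(v)\ord_x$.
\item[(V2)] Given a log resolution of finitely many divisors, $v$ retracts to a monomial valuation on it (possibly trivial). The retraction has the same values on these divisors, no larger log discrepancy, and a center containing that of $v$.
\end{enumerate}

Fix $\ell$ with $\ell L$ very ample. All degrees below are positive multiples of $\ell$. Put $R_k=H^0(Y,kL)$ and $N_k=\dim R_k$. There is a constant $C_0$ with $\ord_xs\leq C_0k$ for all $x$ and all nonzero $s\in R_k$.

Let $Z_k(v)$ be the minimum of $\sum_ie^{-v(s_i)}$ over all bases of $R_k$. It is attained by any basis adapted to the filtration defined by $v$. For $t>0$ put
$$\Phi_k(v)=\frac{kA(v)}t+\log\frac{Z_k(v)}{N_k},\qquad\theta_k(x)=\inf\{\Phi_k(v): v\text{ passes through }x\}.$$

\subsection*{Step 1. The choice of $t$}
The left hand side of \eqref{S} is the limit of the mean of $\ord_y/k$ over a basis adapted to $\ord_y$. Test $v=(\varepsilon/k)\ord_y$ with a small fixed $\varepsilon$. We find $\eta>0$ and $t_0<n+1$ such that $\theta_k(y)\leq-\eta$ for all $t\in[t_0,n+1]$ and all large $k$.

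By (V1) we have $\Phi_k(v)\geq-C_0kA(v)$. So every minimizer satisfies $kA(v)/t\geq\alpha_0$, where $\alpha_0=\eta/(C_0(n+1))$ does not depend on $t$. Fix $t\in[t_0,n+1)$ with
\begin{equation}\label{tchoice}
\frac1t<\int_0^1x^ne^{(1-x)\alpha_0}dx .
\end{equation}

The bundle $kL$ generates $(k/\ell)$-jets. By (V1), a fixed positive proportion of any basis of $R_k$ therefore has $v(s_i)\leq kA(v)/t$. Thus $\theta_k(y)$ is bounded below, and $\theta=\liminf_k\theta_k(y)$ is finite.

\subsection*{Step 2. Minimizers}
For a basis $\mathbf{s}=(s_i)$ of $R_k$, let $\Lambda_x(\mathbf{s})$ be the set of $\lambda\in\mathbb{R}_{\geq0}^{N_k}$ such that some $v$ through $x$ satisfies $v(s_i)\geq\lambda_iA(v)$ for all $i$. It is compact by (V1) and (V2). For rational $\lambda\neq0$ and sufficiently divisible $M$, put
$$\mathfrak{a}_\lambda=\sum_{\lambda_i>0}(s_i)^{M/\lambda_i}.$$
Then $\lambda\in\Lambda_x(\mathbf{s})$ if and only if $(Y,\mathfrak{a}_\lambda^{1/M})$ is not klt at $x$.

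If the entries of $\lambda$ are decreasing, this condition depends only on $x$ and on the flag defined by $\mathbf{s}$. It is Zariski closed in these data by the semicontinuity of log canonical thresholds \cite{DK}, \cite[Section 9.5.D]{Laz}. Put $\Lambda_x=\bigcup_{\mathbf{s}}\Lambda_x(\mathbf{s})$. Since the flag variety is projective, $\{x:\lambda\in\Lambda_x\}$ is Zariski closed for rational $\lambda$.

The set $\Lambda_x$ is also compact. Indeed, let $\lambda$ be a limit point, and approximate it from below by an increasing sequence of rational vectors of $\Lambda_x$. The corresponding closed sets of flags are nonempty and nested, so they contain a common flag.

Now $\theta_k(x)$ is the infimum of
\begin{equation}\label{fun}
\frac{k\alpha}t+\log\Bigl(\frac1{N_k}\sum_ie^{-\alpha\lambda_i}\Bigr),\qquad\alpha>0,\ \lambda\in\Lambda_x .
\end{equation}
Some $\lambda_i$ is zero because $kL$ is free, so \eqref{fun} tends to infinity with $\alpha$. Hence the negative number $\theta_k(y)$ is attained.

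Let $v$ be a minimizer, with center $W$. For $x\in W$ we have $\theta_k(x)\leq\theta_k(y)$. If the inequality is strict, then $\Lambda_x$ contains a rational vector outside $\Lambda_y$. Such points $x$ lie in countably many closed sets not containing $y$. Therefore $v$ is also a minimizer at a very general point $x\in W$.

\subsection*{Step 3. The center is a point}
Let $k$ run through a sequence with $\theta_k(y)\to\theta$. We show that, for large $k$, every minimizer at $y$ has center $\{y\}$. Suppose that a minimizer $v$ has a center $W$ of dimension $d\geq1$.

On a suitable log smooth model, $v$ is monomial with positive weights in the local equations $z$ of a stratum $S$ dominating $W$. Take a very general $x\in W$ and a general point of $S$ over $x$. There we have local coordinates $(z,\xi,\zeta)$, where $\xi_1,\dots,\xi_d$ are ratios of sections of $\ell L$ which restrict to coordinates of $W$ at $x$.

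Order the monomials by $v$-weight, then by degree in $\xi$, then by total degree, and then lexicographically. Let $\Gamma_j$ be the set of least exponents of the nonzero elements of $R_j$. Take a basis $(s_i)$ of $R_k$ with distinct least exponents. It is adapted to $v$. Let $\beta_i\in\mathbb{N}^d$ be the $\xi$-part of the least exponent of $s_i$.

Give each $\xi_i$ the weight $\varepsilon$. The resulting valuation $v_\varepsilon$ has center $x$ and $A(v_\varepsilon)=A(v)+d\varepsilon$. For small $\varepsilon$ we have $v_\varepsilon(s_i)=v(s_i)+\varepsilon|\beta_i|$. Since $v$ is a minimizer at $x$,
\begin{equation}\label{var}
\sum_ie^{-v(s_i)}|\beta_i|\leq\frac{kd}tZ_k(v).
\end{equation}

For an exponent $\gamma$ of $(z,\zeta)$, let $\Gamma_j^\gamma\subset\mathbb{N}^d$ be the corresponding slice of $\Gamma_j$. Let $H_i\subset\mathbb{N}^d$ be the set of least exponents of the nonzero restrictions of $R_i$ to $W$. Then $\Gamma_j^\gamma+H_i\subset\Gamma_{j+i}^\gamma$ and $\{0,1\}^d\subset H_{n\ell}$.

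In the embedding by $\ell L$, the variety $W$ has degree at least $\ell^d$. Project it birationally onto a hypersurface of the same degree. For $i\geq\ell^{n+1}$ we obtain
$$|H_i|\geq\sum_{q=0}^{\ell^d-1}\binom{i/\ell-q+d}{d}\geq\frac{(i-\ell^{n+1})^d}{d!}.$$
The Brunn--Minkowski inequality for unions of unit cubes gives $|I+J+\{0,1\}^d|^{1/d}\geq|I|^{1/d}+|J|^{1/d}$ for finite nonempty $I,J\subset\mathbb{N}^d$. Put $C_1=n\ell+\ell^{n+1}$ and $r=(d!\,|\Gamma_k^\gamma|)^{1/d}$. Then for $j\leq k-C_1$ we have
$$d!\,|\Gamma_j^\gamma|\leq\max\{0,\ r-(k-j-C_1)\}^d .$$

Among subsets of $\mathbb{R}^d_{\geq0}$ of given volume, the integral of $\xi_1+\dots+\xi_d$ is smallest on a standard simplex. Applying this to $\Gamma_k^\gamma+[0,1]^d$, we get
$$\sum_{\beta\in\Gamma_k^\gamma}\Bigl(|\beta|+\frac d2\Bigr)\geq\frac{d\,r^{d+1}}{(d+1)!}\geq d\ell\sum_{j\leq k-C_1-\ell}|\Gamma_j^\gamma| .$$
Multiply by $e^{-w}$, where $w$ is the $v$-weight of $\gamma$, and sum over $\gamma$. With \eqref{var} this yields
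$$\Bigl(\frac kt+\frac12\Bigr)Z_k(v)\geq\ell\sum_{j\leq k-C_1-\ell}Z_j(v).$$
On the other hand, $\Phi_j(v)\geq\theta_j(y)$ and $\Phi_k(v)=\theta_k(y)$. Hence
$$\frac{Z_j(v)}{Z_k(v)}\geq\frac{N_j}{N_k}\,e^{\theta_j(y)-\theta_k(y)}\,e^{(1-j/k)\alpha_0}.$$
None of the constants depends on $v$ or $W$. If such a $v$ existed for infinitely many $k$ in our sequence, dividing by $kZ_k(v)$ and letting $k\to\infty$ would contradict \eqref{tchoice}.

\subsection*{Step 4. The divisor}
Fix a large $k$ as in Step 3, a minimizer $v$ at $y$, and an adapted basis $\mathbf{s}$. Let $D_i$ be the divisor of $s_i$.

We claim that $\Lambda_y(\mathbf{s})$ is convex. Let $\lambda\neq0$ be a rational vector dominated by a convex combination of $\lambda',\lambda''\in\Lambda_y(\mathbf{s})$. By compactness it suffices to show that $\lambda\in\Lambda_y(\mathbf{s})$. The summation formula \cite{JoM} reads
$$\mathcal{J}(\mathfrak{a}_\lambda^{1/M})=\sum\mathcal{J}\Bigl(\sum_{\lambda_i>0}\frac{\tau_i}{\lambda_i}D_i\Bigr),$$
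where the outer sum is over all $\tau_i\geq0$ with $\sum\tau_i=1$. If $\lambda\notin\Lambda_y(\mathbf{s})$, one of the divisors on the right is klt at $y$. Then $\sum\tau_i\lambda_i'/\lambda_i<1$ and $\sum\tau_i\lambda_i''/\lambda_i<1$. Taking the convex combination gives $1<1$, which proves the claim.

Now put $\lambda_i=v(s_i)/A(v)$ and $p_i=e^{-v(s_i)}/Z_k(v)$. Differentiate \eqref{fun} at its minimum, in $\alpha$ and along segments in $\Lambda_y(\mathbf{s})$. We obtain $\sum p_i\lambda_i=k/t$, and $\sum p_i\lambda_i'\leq k/t$ for all $\lambda'\in\Lambda_y(\mathbf{s})$. Thus the $\mathbb{R}$-divisor
$$D=\frac tk\sum p_iD_i\sim_{\mathbb{R}}tL$$
is log canonical at $y$, and $v(D)=A(v)$.

No valuation $w$ through $y$ with positive-dimensional center satisfies $w(s_i)\geq\lambda_iA(w)$ for all $i$, since a multiple of it would be a minimizer. By (V2) and compactness, the same holds for a rational $\lambda'\leq\lambda$ close to $\lambda$. So $(Y,\mathfrak{a}_{\lambda'}^{1/M})$ is klt on a punctured neighborhood of $y$, while $v(\mathfrak{a}_{\lambda'})\geq MA(v)$.

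Twist $\mathfrak{a}_{\lambda'}$ by a large power of $L$, and let $D'$ be $1/M$ times the average of many general members. Then $D'\sim_\QQ t'L$ for some $t'$, the pair $(Y,D')$ is klt on a punctured neighborhood of $y$, and $v(D')\geq A(v)$.

For small $\varepsilon>0$ we have $(1-\varepsilon)t+\varepsilon t'<n+1$. The divisor $(1-\varepsilon)D+\varepsilon D'$ is klt on a punctured neighborhood of $y$, but not at $y$. Raising the coefficients of the $D_i$ and of $D'$ slightly to rational numbers gives the required $G$. \qed

\begin{thebibliography}{BCHM}
\bibitem[AS]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).
\bibitem[BP08]{BP08} B. Berndtsson and M. P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).
\bibitem[BP10]{BP10} B. Berndtsson and M. P\u{a}un, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.
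\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Dem96]{Dem96} J.-P. Demailly, \emph{Effective bounds for very ample line bundles}, Invent. Math. 124 (1996).
\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem[DEL]{DEL} J.-P. Demailly, L. Ein and R. Lazarsfeld, \emph{A subadditivity property of multiplier ideals}, Michigan Math. J. 48 (2000).
\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
\bibitem[Deng]{Deng} Y. Deng, \emph{Applications of the Ohsawa--Takegoshi extension theorem to direct image problems}, arXiv:1703.07279.
\bibitem[Dut]{Dut} Y. Dutta, \emph{On the effective freeness of the direct images of pluricanonical bundles}, arXiv:1701.08830.
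\bibitem[DM]{DM} Y. Dutta and T. Murayama, \emph{Effective generation and twisted weak positivity of direct images}, arXiv:1712.08723.
\bibitem[Eji]{Eji} S. Ejiri, \emph{Notes on direct images of pluricanonical bundles}, arXiv:2210.05157.
\bibitem[FM]{FM} O. Fujino and S. Mori, \emph{A canonical bundle formula}, J. Differential Geom. 56 (2000).
\bibitem[KF]{KF} K. Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. 140 (2018).
\bibitem[Fuj87]{Fuj87} T. Fujita, \emph{On polarized manifolds whose adjoint bundles are not semipositive}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[GHS]{GHS} I. Glazer, Y. Hendel and S. Sodin, \emph{Integrability of pushforward measures by analytic maps}, arXiv:2202.12446.
\bibitem[Han]{Han} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.
\bibitem[Iwai]{Iwai} M. Iwai, \emph{On the global generation of direct images of pluri-adjoint line bundles}, arXiv:1712.06293.
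\bibitem[JM]{JM} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem[JoM]{JoM} S.-Y. Jow and E. Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008).
\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{On a relative version of Fujita's freeness conjecture}, arXiv:math/0011219.
\bibitem[Kol95]{Kol95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.
\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
\bibitem[OAI]{OAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, github.com/openai/math.
\bibitem[PT]{PT} M. P\u{a}un and S. Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).
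\bibitem[PS14]{PS14} M. Popa and C. Schnell, \emph{On direct images of pluricanonical bundles}, Algebra Number Theory 8 (2014).
\end{thebibliography}
\end{document}
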